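\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Corr}{\mathsf{Corr}}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\Up}{\mathsf{Up}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\crank}{\mathsf{rank}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Junta-Correlation is Testable with $2^{\tilde O(k^{1/4})}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

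\begin{document}
\maketitle

\begin{abstract}
Tolerant junta testing asks how many queries to $f:\{-1,1\}^n\to\{-1,1\}$ are needed to estimate its distance from the nearest $k$-junta. For any $\frac12>c_u>c_\ell\ge0$ and $\epsilon=c_u-c_\ell$, we give an adaptive algorithm that makes $2^{k^{1/4}\polylog(k/\epsilon)}$ queries and tells apart the following cases:
\begin{enumerate}
\item some $k$-junta is within distance $c_\ell$ of $f$;
\item every $k$-junta is at distance at least $c_u$ from $f$.
\end{enumerate}
De, Mossel and Neeman solved this problem with $2^k\poly(k/\epsilon)$ queries. The best previous bound, due to Chen, Patel and Servedio, was $2^{k^{1/3}\polylog(k/\epsilon)}$.

Our main tool is a general reduction. It bounds the query complexity by a polynomial in the rank needed to approximate the set containment matrix, in mean square, under product distributions.
\end{abstract}

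\section{Introduction}

A $k$-junta is a function $g:\{-1,1\}^n\to\{-1,1\}$ that depends on at most $k$ coordinates. We write $\mathcal J_{n,k}$ for the class of these functions and $\dist(f,g)=\Pr_x[f(x)\ne g(x)]$, with $x$ uniform. Fischer \emph{et al.}~\cite{FKRSS} showed that juntas can be told apart from functions $\epsilon$-far from all juntas with a number of queries independent of $n$. Blais~\cite{Blais} reduced this number to $O(k\log k+k/\epsilon)$.

\paragraph{Tolerant testing}
These testers may reject a function that is merely close to a junta. The following stronger requirement is due to Parnas, Ron and Rubinfeld~\cite{PRR}.

\begin{definition}
Let $\frac12>c_u>c_\ell\ge0$. A $(c_u,c_\ell)$-tolerant tester for $k$-juntas queries $f$ and, with probability at least $2/3$, accepts if $\dist(f,\mathcal J_{n,k})\le c_\ell$ and rejects if $\dist(f,\mathcal J_{n,k})\ge c_u$.
\end{definition}

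To build such a tester it suffices to estimate the \emph{junta correlation}
\[
\Corr_k(f)=\max_{g\in\mathcal J_{n,k}}\E[fg]=1-2\,\dist(f,\mathcal J_{n,k}).
\]
Blais \emph{et al.}~\cite{BCELR} handled the case $c_u>16c_\ell$. De, Mossel and Neeman~\cite{DMN} removed this restriction by estimating $\Corr_k(f)$ to within $\epsilon$ using $2^k\poly(k,1/\epsilon)$ queries. Iyer, Tal and Whitmeyer~\cite{ITW} improved the bound to $2^{\tilde O(\sqrt{k/\epsilon})}$. Nadimpalli and Patel~\cite{NP} obtained $2^{\tilde O(\sqrt{k\log(1/\epsilon)})}\poly(k/\epsilon)$ without adaptivity, which is essentially optimal for non-adaptive algorithms~\cite{CDLNS,NP}. To our knowledge, the best adaptive bound is the following.

\begin{theorem}[Chen, Patel and Servedio~\cite{CPS}]
$\Corr_k(f)$ can be estimated to within $\epsilon$ using $2^{k^{1/3}\polylog(k/\epsilon)}$ queries.
\end{theorem}

The best adaptive lower bound is $k^{\Omega(\log(1/\epsilon))}$, due to Chen and Patel~\cite{CP}; see Tal and Yuan~\cite{TY} for an extension and a recent account of the problem. Our main result lowers the exponent in the upper bound from $1/3$ to $1/4$.

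\begin{theorem}\label{thm:main}
There is an algorithm \textsf{Optimistic-correlation} that takes $k\ge1$, $\epsilon\in(0,\frac12)$ and query access to $f:\{-1,1\}^n\to\{-1,1\}$, and makes
\[
2^{O(k^{1/4}\log^{C}(k/\epsilon))}
\]
queries, where $C$ is an absolute constant. With probability at least $2/3$ it outputs
\begin{enumerate}
\item a number $\widehat{\Corr}$ with $|\widehat{\Corr}-\Corr_k(f)|\le\epsilon$, and
\item at most $k$ disjoint sets of coordinates, such that some junta on at most one coordinate from each set has correlation at least $\Corr_k(f)-\epsilon$ with $f$.
\end{enumerate}
\end{theorem}

The algorithm of~\cite{DMN} also prints the truth table of a nearly optimal junta. That table has $2^k$ bits, so the second output above takes its place. We count only queries; our running time is exponential in $k$. We have not tried to make $C$ small.

\begin{corollary}
For all $\frac12>c_u>c_\ell\ge0$ there is a $(c_u,c_\ell)$-tolerant tester for $k$-juntas making $2^{k^{1/4}\polylog(k/(c_u-c_\ell))}$ queries.
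\end{corollary}
\begin{proof}
Take $\epsilon=(c_u-c_\ell)/2$ and accept if $\widehat\Corr\ge1-c_u-c_\ell$. In the close case $\Corr_k(f)$ exceeds this threshold by at least $2\epsilon$. In the far case it falls short by at least $2\epsilon$.
\end{proof}

Theorem~\ref{thm:main} is the combination of two statements about the following quantity.

\begin{definition}
Let $\crank(m,k,\eta)$ be the least $r$ with the following property. For every distribution $\mu$ on subsets of $[m]$ and every distribution $\nu$ on subsets of $[m]$ of size at most $k$, there is a real matrix $P$ of rank at most $r$ such that
\[
\E_{S\sim\mu,\;U\sim\nu}\big(\one[S\subseteq U]-P(S,U)\big)^2\le\eta,
\]
where $S$ and $U$ are independent.
\end{definition}

\begin{theorem}\label{thm:reduction}
There are $m=\poly(k/\epsilon)$ and $\eta=\poly(\epsilon/k)$ such that, given any $r\ge\max(1,\crank(m,k,\eta))$, the two outputs in Theorem~\ref{thm:main} can be produced with probability at least $2/3$ using $\poly(r,k,1/\epsilon)$ queries.
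\end{theorem}

\begin{theorem}\label{thm:rank}
For $m\ge 2$ and $\eta\in(0,\frac12)$, we have $\crank(m,k,\eta)\le2^{k^{1/4}\polylog(km/\eta)}$.
\end{theorem}

Theorem~\ref{thm:reduction} is our main new contribution. It asks nothing of $P$ except low rank, so any improvement of Theorem~\ref{thm:rank} gives a better tester. It also gives one explanation for the connection with agnostically learning conjunctions observed in~\cite{CPS}, since $\one[S\subseteq U]$ is a conjunction evaluated at $S$.

The exponent $1/4$ in Theorem~\ref{thm:rank} has a precedent. Under product distributions, set disjointness on $N$ elements has classical communication complexity $\tilde\Theta(\sqrt N)$~\cite{BFS}. Bottesch, Gavinsky and Klauck~\cite{BGK} give the bound $\tilde\Theta(N^{1/4})$ for its quantum complexity at constant error, and quantum protocols yield low-rank approximations~\cite{BdW}. Theorem~\ref{thm:rank} should be regarded as a matrix version of their upper bound, with inverse-polynomial error. We give a direct proof that does not rely on their result.

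\subsection{Overview of techniques}

\subsubsection*{Sketch of the algorithm \textsf{Optimistic-correlation}}

\begin{enumerate}
\item We split the coordinates at random into $m=\poly(k/\epsilon)$ blocks, as in~\cite{FKRSS,Blais,BCELR}. For a set $U$ of blocks, let $g_U$ be the average of $f$ over the blocks outside $U$. Using low-degree influences, as in~\cite{DMN}, we show that $\max_{|U|\le k}\|g_U\|_1$ is close to $\Corr_k(f)$. No coordinate oracles are needed.

\item Take $S$ from the spectral distribution of $f$. A low-rank approximation of $\one[S\subseteq U]$ then says that the functions $g_U$ lie near a low-dimensional subspace. We do not know this subspace, and we cannot afford to test every $g_U$ against a candidate.

\item Instead we compute an \emph{upper bound} on every $\|g_U\|_1$ from a short list of sets. The bound is valid for any list, and it is nearly tight for $U$ once the list explains $U$. It comes from a telescoping identity of the kind used by Bazzi and Razborov to construct sandwiching polynomials~\cite{Bazzi,Razborov}.

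\item We repeatedly add to the list the set with the largest upper bound. Either this set is nearly optimal, or it doubles a certain determinant. Low rank limits the number of doublings. This is the optimism principle and the log-determinant potential from bandit optimization~\cite{DHK,SKKS}.
\end{enumerate}

\subsubsection*{Sketch of the rank bound}

Hashing reduces the problem to detecting a unique common element of independent random sets $A,B\subseteq[N]$, where $N=2k$. Suppose $|A|\le a$ and $|B|\le b$.

If $\min(a,b)$ is about $\sqrt N$, a Chebyshev polynomial of degree about $N^{1/4}$ in $|A\cap B|$ suffices, as in~\cite{NS}. Otherwise we remove from $A$ and $B$ their \emph{chunks}: sets from a fixed dictionary in which $A$ or $B$ is unusually dense. The chunks are small and few, and we treat them recursively.

For what remains, we partition the space of sets $B$ into cells in which $|A\cap B|$ is concentrated. A small intersection then forces $A$ to avoid most places where $B$ is likely to be. This lets us reduce $a$ or $b$ and recurse again.

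The concentration step adapts the sifting and unbalancing arguments of Kelley and Meka~\cite{KM} and their versions for matrices~\cite{KLM,AFKLM}. The cells are chosen with an entropy penalty, in the spirit of Eldan's decompositions of measures~\cite{Eldan}.

\section{Preliminaries}

We write $\log$ for the base-$2$ logarithm. For functions and random variables, $\|\cdot\|_p$ is the $L_p$ norm. For vectors, $\|\cdot\|$ is the Euclidean norm.

Let $f=\sum_S\hat f(S)\chi_S$ be the Fourier expansion of $f$, so that $\sum_S\hat f(S)^2=1$. For $T\subseteq[n]$ put
\[
f_T=\E[f\mid x_T]=\sum_{S\subseteq T}\hat f(S)\chi_S .
\]
The best Boolean function of $x_T$ is the sign of $f_T$. Hence $\Corr_k(f)=\max_{|T|\le k}\|f_T\|_1$.

\subsection{Approximate rank}

\begin{definition}
For a $0/1$ matrix $F$, let $\cost(F)=\log(1+\rho)$, where $\rho$ is the least rank of a real matrix within $1/3$ of $F$ in every entry.
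\end{definition}

A \emph{rectangle} is a product of a set of rows and a set of columns. Applying a polynomial of degree $d$ to every entry of a matrix of rank $\rho$ gives a matrix of rank at most $(1+\rho)^d$. The following two consequences are standard.

\begin{lemma}\label{lem:or}
Let $q,s\ge1$ and $\delta\in(0,\frac12)$.
\begin{enumerate}
\item If $\cost(F)\le q$, then some matrix of rank $2^{O(q\log(1/\delta))}$ is within $\delta$ of $F$ in every entry.
\item Let $R_1,\dots,R_M$ be rectangles such that each entry lies in at most $s$ of them. Let $F_c$ be a $0/1$ matrix on $R_c$ of cost at most $q$, extended by zero outside $R_c$. Then
\[
\cost\Big(\bigvee_cF_c\Big)=O\big(\sqrt s\,(\log(2M)+q\log(2s))\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The map $z\mapsto\frac35(z+\frac13)$ sends $[-\frac13,\frac13]$ to $[0,\frac25]$ and $[\frac23,\frac43]$ to $[\frac35,1]$. Compose it with the polynomial giving the probability that a majority of $O(\log(1/\delta))$ coins of a given bias show heads. This proves the first part.

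For the second, approximate each $F_c$ on $R_c$ to within $1/(10s)$ and add the results. The sum has rank at most $M2^{O(q\log(2s))}$. Its entries $z$ lie in $[-0.1,0.1]$ where the OR is $0$, and in $[0.9,s+0.1]$ where the OR is $1$.

Let $T_d$ be the Chebyshev polynomial of degree $d=\lceil2\sqrt s\rceil$. For $y\ge0$ we have $1+d^2y\le T_d(1+y)\le e^{d\sqrt{2y}}$. So $T_d(1+(0.9-z)/s)$ lies in $[4,70]$ in the first case and in $[-1,1]$ in the second. Finally apply a fixed polynomial that is within $1/3$ of $0$ on $[4,70]$ and within $1/3$ of $1$ on $[-1,1]$.
\end{proof}

\section{Construction of coordinate blocks}

Set $\tau=10^{-6}\epsilon^4/k^2$ and $m=\lceil100k^2/\tau^2\rceil$. Place each coordinate independently and uniformly in one of the blocks $I_1,\dots,I_m$. For $U\subseteq[m]$ define
\[
g_U=f_{\bigcup_{j\in U}I_j},\qquad\text{and let}\qquad\Opt=\max_{|U|\le k}\|g_U\|_1 .
\]
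Any $k$ coordinates lie in at most $k$ blocks, and conditional expectation contracts the $L_1$ norm. So $\Opt\ge\Corr_k(f)$. The next lemma gives an approximate converse.

\begin{lemma}\label{lem:blocks}
With probability at least $0.97$ the following holds. For every $U$ with $|U|\le k$ there is a set $T$, consisting of at most one coordinate from each block in $U$, such that $\|g_U-f_T\|_2\le\epsilon/4$. In particular, $\Opt\le\Corr_k(f)+\epsilon/4$.
\end{lemma}
\begin{proof}
Let $w_i=\sum_{S\ni i,\,|S|\le k}\hat f(S)^2$, so that $\sum_iw_i\le k$. Call $i$ \emph{heavy} if $w_i\ge\tau$ and \emph{light} otherwise. Let $\Lambda_j$ be the sum of $w_i$ over the light $i\in I_j$. Let $Z$ be the sum of $\hat f(S)^2$ over the sets $S$ that have $|S|>k$ and meet at most $k$ blocks. Each of the following events has probability at least $0.99$.
\begin{itemize}
\item The heavy coordinates lie in distinct blocks. Indeed, there are at most $k/\tau$ of them.
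\item $\sum_j\Lambda_j^2\le200\tau k$. Indeed, this sum has mean at most $\tau k+k^2/m\le2\tau k$.
\item $Z\le\tau^2$. Indeed, $k+1$ given coordinates have a collision with probability at most $k^2/m$, so $\E Z\le\tau^2/100$.
\end{itemize}
Assume all three, and let $T$ be the set of heavy coordinates in the blocks of $U$. A set $S$ in the Fourier support of $g_U-f_T$ either is counted in $Z$, or has $|S|\le k$ and contains a light coordinate from a block of $U$. By Cauchy--Schwarz,
\[
\|g_U-f_T\|_2^2\le Z+\sum_{j\in U}\Lambda_j\le\tau^2+\sqrt{200\tau k^2}\le\epsilon^2/16.\qedhere
\]
\end{proof}

\section{Description of \textsf{Optimistic-correlation}}

This section proves Theorem~\ref{thm:reduction}. The algorithm queries $f$ only through the following sampling routine, which is described and analyzed in Appendix~\ref{app}.

\begin{lemma}\label{lem:estimate}
There is an algorithm \textsf{Estimate-norms} that takes sets $T_1,\dots,T_M\subseteq[n]$ and $\alpha,\delta\in(0,\frac12)$, and makes $\poly(M,1/\alpha,\log(1/\delta))$ queries. With probability at least $1-\delta$, it estimates $\|\sum_ic_if_{T_i}\|_1$ to within $\alpha$ simultaneously for all $c\in[-1,1]^M$.
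\end{lemma}

\subsection{Upper bounds from a list}

Let $D_j$ be the orthogonal projection that subtracts from a function its average over the block $I_j$. Thus $D_jg_V=g_V-g_{V\setminus\{j\}}$.

For $U\subseteq[m]$ write $U^{(j)}=U\cup\{j,\dots,m\}$, so that $U^{(1)}=[m]$ and $U^{(m+1)}=U$. The difference $g_{U^{(j)}}-g_{U^{(j+1)}}$ is $0$ if $j\in U$ and is $D_jg_{U^{(j)}}$ otherwise. Summing over $j$ gives
\begin{equation}\label{eq:telescope}
g_U=f-\sum_{j\notin U}D_j\,g_{U^{(j)}} .
\end{equation}
Given a list $V_1,\dots,V_{t-1}\subseteq[m]$ and coefficients $c_{j,s}\in[-1,1]$, we imitate this identity using only the list:
\[
h_{U,c}=f-\sum_{j\notin U}D_j\sum_{s<t}c_{j,s}\,g_{V_s^{(j)}},\qquad\Up_t(U)=\min_c\|h_{U,c}\|_1 .
\]
Fix $\lambda=(\epsilon/8m)^2$ and define the residuals
\[
\rho_{t,j}(U)=\min_{c\in\mathbb R^{t-1}}\Big(\Big\|g_{U^{(j)}}-\sum_{s<t}c_s\,g_{V_s^{(j)}}\Big\|_2^2+\lambda\|c\|^2\Big).
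\]

\begin{lemma}\label{lem:upper}
For every $U$ we have $\Up_t(U)\ge\|g_U\|_1$. If $\rho_{t,j}(U)\le\lambda$ for all $j\in[m]$, then also $\Up_t(U)\le\|g_U\|_1+\epsilon/8$.
\end{lemma}
\begin{proof}
For $j\notin U$, averaging over the blocks outside $U$ annihilates the range of $D_j$. So this averaging maps $h_{U,c}$ to $g_U$, and $\|h_{U,c}\|_1\ge\|g_U\|_1$.

For the second claim, let $c_{j,\cdot}$ attain $\rho_{t,j}(U)$. Then $\|c_{j,\cdot}\|\le1$, so these coefficients are allowed. Also, they approximate $g_{U^{(j)}}$ to within $\sqrt\lambda$ in $L_2$. By~\eqref{eq:telescope}, $\|h_{U,c}-g_U\|_2\le m\sqrt\lambda=\epsilon/8$.
\end{proof}

Next we show that, near a low-dimensional subspace, few residuals can be large.

\begin{lemma}\label{lem:det}
Let $w_1,\dots,w_R$ be vectors of norm at most $1$. Suppose their squared distances to some subspace of dimension at most $r$ sum to at most $\eta R$. Put $\rho_t=\min_c(\|w_t-\sum_{s<t}c_sw_s\|^2+\lambda\|c\|^2)$. Then
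\[
|\{t:\rho_t>\lambda\}|\le\frac{r\ln(1+R/\lambda)+\eta R/\lambda}{\ln2}.
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the Gram matrix of the $w_t$. The vectors $(w_t,\sqrt\lambda\,e_t)$ have Gram matrix $\Gamma+\lambda I$. The squared distance from the $t$-th of them to the span of the earlier ones is $\lambda+\rho_t$. Hence
\[
\det(I+\Gamma/\lambda)=\prod_t(1+\rho_t/\lambda)\ge2^{|\{t:\rho_t>\lambda\}|}.
\]
Every eigenvalue of $\Gamma$ is at most $R$. By the Eckart--Young theorem, those after the $r$ largest sum to at most $\eta R$. So $\ln\det(I+\Gamma/\lambda)\le r\ln(1+R/\lambda)+\eta R/\lambda$.
\end{proof}

\subsection{The algorithm}

Set $\eta=\lambda/(4m)$, let $r\ge\max(1,\crank(m,k,\eta))$, and put $R=\lceil9m^2r^2/\lambda\rceil$. Every call to \textsf{Estimate-norms} uses $\alpha=\epsilon/8$ and $\delta=1/(10(R+1))$.

\begin{center}
\fbox{\begin{minipage}{0.92\linewidth}
\textbf{Algorithm} \textsf{Optimistic-correlation}
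\begin{enumerate}
\item Draw the blocks $I_1,\dots,I_m$.
\item For $t=1,\dots,R$:
\begin{enumerate}
\item Run \textsf{Estimate-norms} for $f$ and the functions $g_{V_s^{(j)}}$ and $g_{V_s^{(j)}\setminus\{j\}}$, with $s<t$ and $j\in[m]$. This estimates every $\|h_{U,c}\|_1$, and hence every $\Up_t(U)$.
\item Let $V_t$ be a set of size at most $k$ with the largest estimated $\Up_t$.
\end{enumerate}
\item Run \textsf{Estimate-norms} for $g_{V_1},\dots,g_{V_R}$. Output the largest estimate of a norm $\|g_{V_t}\|_1$, together with the blocks in that $V_t$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
There are $R+1$ calls to \textsf{Estimate-norms}, each with at most $2mR+1$ sets. This gives the query bound. With probability at least $0.87$, all calls succeed and the conclusion of Lemma~\ref{lem:blocks} holds. Assume this.

We first find a round in which all residuals of the chosen set are small. Fix $j\in[m]$. For $S\subseteq[n]$, let $\pi_j(S)$ be the set of indices $i<j$ such that $S$ meets $I_i$. Then
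\[
g_{V_t^{(j)}}=\sum_S\hat f(S)\,\one[\pi_j(S)\subseteq V_t]\,\chi_S .
\]
Let $\mu$ be the law of $\pi_j(S)$ when $S$ has probability $\hat f(S)^2$. Let $\nu$ be the law of $V_t$ for uniform $t\in[R]$. Take the matrix $P$ from the definition of $\crank(m,k,\eta)$. The functions
\[
\sum_S\hat f(S)\,P(\pi_j(S),V_t)\,\chi_S,\qquad t\in[R],
\]
span a space of dimension at most $r$. By Parseval, their squared distances to the respective $g_{V_t^{(j)}}$ sum to at most $\eta R$. So Lemma~\ref{lem:det} applies with $w_t=g_{V_t^{(j)}}$.

Now sum over $j$ and use $\ln(1+y)\le\sqrt y$. The number of rounds $t$ with $\rho_{t,j}(V_t)>\lambda$ for some $j$ is at most
\[
\frac{mr\sqrt{R/\lambda}+R/4}{\ln2}\le\frac{R/3+R/4}{\ln2}<R .
\]
Hence some round $t$ has $\rho_{t,j}(V_t)\le\lambda$ for all $j$. For this round, Lemma~\ref{lem:upper} and the choice of $V_t$ give
\[
\|g_{V_t}\|_1\ge\Up_t(V_t)-\frac\epsilon8\ge\max_{|U|\le k}\Up_t(U)-\frac{3\epsilon}8\ge\Opt-\frac{3\epsilon}8 .
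\]
The output number therefore lies in $[\Opt-\epsilon/2,\Opt+\epsilon/8]$, and the output set $U$ has $\|g_U\|_1\ge\Opt-5\epsilon/8$. Both guarantees now follow from Lemma~\ref{lem:blocks} and $\Opt\ge\Corr_k(f)$.
\end{proof}

\section{The rank of set containment}

It remains to prove Theorem~\ref{thm:rank}. We work with the following problem.

\begin{definition}
Let $N\ge1$ and $0<a,b\le N$. An \emph{$(N,a,b)$-instance} consists of finite probability spaces $\cX$ and $\cY$, a set $W$ with $|W|\le N$, and sets $A_x,B_y\subseteq W$ for $x\in\cX$ and $y\in\cY$, with $|A_x|\le a$ and $|B_y|\le b$. Its \emph{load} is $L=ab/N$.

A \emph{detector with error $\delta$} is a $0/1$ matrix $F$ on $\cX\times\cY$ such that $F(x,y)=0$ whenever $A_x\cap B_y=\emptyset$, and, for independent $x$ and $y$,
\[
\Pr\big[\,|A_x\cap B_y|=1\text{ and }F(x,y)=0\,\big]\le\delta .
\]
\end{definition}

\begin{lemma}\label{lem:detector}
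There are absolute constants $\ell_0,C_1,C_2$ such that the following holds for every integer $\ell\ge\ell_0$. Every $(N,a,b)$-instance with $N\le e^{\ell-1}$ has a detector with error at most $e^{-\ell}Nab$ and cost at most
\[
\ell^{C_1}N^{1/4}\big(\log\max(L,2)\big)^{C_2}.
\]
\end{lemma}

We first deduce the theorem, using hashing and Valiant--Vazirani isolation~\cite{VV}.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Fix $\mu$ and $\nu$. Choose $\gamma$ uniformly from $\{0,\dots,\lfloor\log m\rfloor\}$. Let $J$ contain each element of $[m]$ independently with probability $2^{-\gamma-1}$. Let $h:[m]\to[2k]$ be a uniformly random map. Define a $(2k,2k,2k)$-instance by
\[
A_S=h(S\cap J),\qquad B_U=[2k]\setminus h(U).
\]
If $S\subseteq U$, these sets are disjoint. Otherwise, consider the value of $\gamma$ with $2^\gamma\le|S\setminus U|<2^{\gamma+1}$. With probability at least $1/(2e)$, the set $J$ contains exactly one element $i$ of $S\setminus U$. Then $h(i)\notin h(U)$ with probability at least $1/2$, in which case $|A_S\cap B_U|=1$. Altogether this has probability $\Omega(1/\log m)$.

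So we can fix $M=O(\log m\cdot\log(1/\eta))$ such instances for which
\[
\Pr[S\not\subseteq U\text{ and no instance has }|A_S\cap B_U|=1]\le\eta/4 .
\]
Apply Lemma~\ref{lem:detector} to each, with $\ell=O(\log(km/\eta))$ large enough that the error is at most $\eta/(4M)$. The OR $F$ of these detectors differs from $\one[S\not\subseteq U]$ with probability at most $\eta/2$.

By Lemma~\ref{lem:or}, some matrix $\tilde F$ of rank $2^{k^{1/4}\polylog(km/\eta)}$ is within $\eta/8$ of $F$ in every entry. Then $P=1-\tilde F$ has mean square error at most $(\eta/8)^2+\frac\eta2(1+\eta/8)^2\le\eta$.
\end{proof}

From now on $\ell$ is a positive integer and $N\le e^{\ell-1}$. We identify subsets of $W$ with their indicator vectors. For a random set $\bB$ and an event $E$ in its probability space, write $v_E=\E[\bB\mid E]\in[0,1]^W$. We write $\bB^*$ for an independent copy of $\bB$.

\subsection{Removing chunks}

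\begin{definition}
A random set is \emph{$(\Theta,\beta)$-flat} if $\|v_E\|^2\le\Theta$ for every event $E$ of probability at least $e^{-\beta}$.
\end{definition}

The first lemma makes a random set flat by removing a few chunks from each outcome.

\begin{lemma}\label{lem:chunks}
Let $\Theta\ge1$ and $\beta\ge0$, and suppose $|A_x|\le a$ for all $x\in\cX$. There is a family $\cZ$ of at most $N^2e^\beta$ subsets of $W$, each of size at least $\Theta$, and a subfamily $\cZ_x\subseteq\cZ$ for each $x$, such that:
\begin{enumerate}
\item $\sum_{Z\in\cZ_x}\sqrt{|Z|}\le a/\sqrt\Theta$ for every $x$;
\item the random set $A'_x=A_x\setminus\bigcup_{Z\in\cZ_x}Z$ is $(4\ell\Theta,\beta)$-flat.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $A'_x=A_x$. Suppose some nonempty $Z$ satisfies
\[
\Pr_x\Big[|A'_x\cap Z|\ge\sqrt{\Theta|Z|}\Big]\ge e^{-\beta}/N .
\]
Add $Z$ to $\cZ$. For each $x$ in this event, add $Z$ to $\cZ_x$ and delete its elements from $A'_x$. Repeat as long as possible.

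Each step lowers $\E|A'_x|$ by at least $e^{-\beta}/N$, so there are at most $N^2e^\beta$ steps. A chosen $Z$ has $|Z|\ge\sqrt{\Theta|Z|}$, that is, $|Z|\ge\Theta$. Item~1 holds because at most $a$ elements are deleted from $A_x$ in total.

At the end, let $E$ have probability at least $e^{-\beta}$. For every nonempty $Z$,
\[
\ip{v_E}{Z}\le\sqrt{\Theta|Z|}+|Z|/N\le2\sqrt{\Theta|Z|}.
\]
So the $i$-th largest entry of $v_E$ is at most $2\sqrt{\Theta/i}$. Hence $\|v_E\|^2\le4\Theta(1+\ln N)\le4\ell\Theta$.
\end{proof}

Flatness controls the moments of the intersection of two independent copies.

\begin{lemma}\label{lem:moment}
If $s$ is a positive integer and $\bB$ is $(\Theta,s\ell)$-flat, then $\|\ip{\bB}{\bB^*}\|_s\le\Theta+1$.
\end{lemma}
\begin{proof}
For a tuple $I\in W^j$, let $E_I$ be the event that all entries of $I$ lie in $\bB$. Then
\[
M_j:=\E\ip{\bB}{\bB^*}^j=\sum_{I\in W^j}\Pr[E_I]^2,\qquad M_{j+1}=\sum_{I\in W^j}\Pr[E_I]^2\,\|v_{E_I}\|^2 ,
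\]
where tuples of probability zero are omitted. For $j<s$, the tuples with $\Pr[E_I]<e^{-s\ell}$ contribute at most $N^se^{-2s\ell}\le1$ to the second sum. Thus $M_{j+1}\le\Theta M_j+1$. Since $M_0=1$, we get $M_s\le(\Theta+1)^s$.
\end{proof}

\subsection{Partitioning into regular cells}

A flat random set can be split into cells in which its centered version has much smaller moments.

\begin{lemma}\label{lem:cells}
Let $0<\xi\le1$ and $\xi^2\Theta\ge1$. Put $s=\lceil2\ell/\xi\rceil$ and $u=s\ell$, and let $\beta\ge\ell+u+(u+1)/\xi^2$. Suppose the random set $\bB$ on $\cY$ is $(\Theta,\beta)$-flat. Then all of $\cY$ except a part of probability at most $e^{-\ell}$ can be partitioned into at most $e^\beta$ cells with the following properties. Conditioned on any one cell, and with $v$ the mean of $\bB$ in that cell:
\begin{enumerate}
\item $\|v_E-v\|\le\xi\sqrt\Theta$ for every event $E$ of probability at least $e^{-u}$;
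\item $\|\ip{\bB-v}{\bB^*-v}\|_{2\ell}\le e^{16}\xi\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\theta=\xi^2/(u+1)$. Suppose the part $\cY'$ not yet covered by cells has probability more than $e^{-\ell}$. Among the sets $G\subseteq\cY'$ with $\Pr[G]\ge e^{-\beta}$, take as the next cell one that maximizes
\[
\|v_G\|^2+\theta\Theta\ln\Pr[G].
\]
This produces at most $e^\beta$ cells. Fix a cell $G$ and let $v=v_G$. Flatness gives $\|v\|^2\le\Theta$, so comparison with $\cY'$ gives $\ln\Pr[G]\ge-\ell-1/\theta$. Therefore every subset of $G$ of relative probability at least $e^{-u}$ was a candidate in the maximization.

\emph{Item 1.} Let $E\subseteq G$ have relative probability $p\ge e^{-u}$. If $1-p<e^{-u}$, then $\|v_E-v\|\le e^{-u}\sqrt N\le1\le\xi\sqrt\Theta$. Otherwise both $E$ and $G\setminus E$ were candidates. Since $v=pv_E+(1-p)v_{G\setminus E}$, maximality gives
\begin{align*}
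p\|v_E-v\|^2&\le p\|v_E\|^2+(1-p)\|v_{G\setminus E}\|^2-\|v\|^2\\
&\le\theta\Theta\Big(p\ln\frac1p+(1-p)\ln\frac1{1-p}\Big)\le\theta\Theta\,p\,(u+1)=p\,\xi^2\Theta .
\end{align*}

\emph{Item 2.} Work inside the cell, and note that $1\le\xi^2\Theta\le\xi\Theta$. By Item~1, $\bB$ is $((\|v\|+\xi\sqrt\Theta)^2,u)$-flat. So Lemma~\ref{lem:moment} gives
\[
\|\ip{\bB}{\bB^*}\|_s\le\|v\|^2+4\xi\Theta .
\]
Item~1 also implies that each of the events $\pm\ip{v}{\bB-v}>\xi\Theta$ has probability less than $e^{-u}$. As $|\ip{v}{\bB-v}|\le N$ always,
\[
\|\ip{v}{\bB-v}\|_s\le\xi\Theta+(2e^{-u})^{1/s}N\le2\xi\Theta .
\]
Let $Y=\ip{\bB-v}{\bB^*-v}$. We have
\[
\Theta+Y=(\Theta-\|v\|^2)+\ip{\bB}{\bB^*}-\ip{v}{\bB-v}-\ip{v}{\bB^*-v},
\]
so $\|\Theta+Y\|_s\le(1+8\xi)\Theta$. All moments of $Y$ are nonnegative, because $\E Y^j=\|\E(\bB-v)^{\otimes j}\|^2$. Keeping one term of the binomial expansion gives
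\[
\binom s{2\ell}\Theta^{s-2\ell}\,\E Y^{2\ell}\le\E(\Theta+Y)^s\le e^{8\xi s}\Theta^s .
\]
Finally, $\binom s{2\ell}\ge\xi^{-2\ell}$ and $8\xi s\le32\ell$. Taking $2\ell$-th roots proves Item~2.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Lemma~\ref{lem:detector}]
The constant $C_2\ge1$ is chosen at the end. Put $C_3=8C_2+12$ and $C_1=50C_3+2$, and take $\ell_0$ sufficiently large. The constants hidden in $O(\cdot)$ below do not depend on $C_1,C_2,C_3$. We fix $\ell$ and use induction on $\lceil Nab\rceil$. By symmetry, assume $a\le b$.

\paragraph{Base case.}
Suppose $a\le\ell^{100C_3}\sqrt N$. The matrix $\one[A_x\cap B_y\ne\emptyset]$ is a detector with no error. It is the OR of the rectangles $\{x:i\in A_x\}\times\{y:i\in B_y\}$ for $i\in W$, and each entry lies in at most $a$ of them. By Lemma~\ref{lem:or}, its cost is $O(\ell^{50C_3+1}N^{1/4})$, which is at most $\ell^{C_1}N^{1/4}$.

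From now on $a>\ell^{100C_3}\sqrt N$. Set
\[
K=L^{1/200}\ge\ell^{C_3},\qquad\Theta_A=Ka^2/N,\qquad\Theta_B=Kb^2/N .
\]
Then $\Theta_A\ge1$, $\Theta_B\ge KL$ and $\Theta_A\Theta_B=K^2L^2$.

\paragraph{Chunk instances.}
Apply Lemma~\ref{lem:chunks} to the sets $A_x$ with parameters $\Theta_A$ and $\beta_A=2\ell^2$. Apply it to the sets $B_y$ with parameters $\Theta_B$ and $\beta_B=K^{40}$. Denote the remainders by $A'_x$ and $B'_y$, or by $\bA$ and $\bB$ when viewed as random sets. For every $x$,
\begin{equation}\label{eq:chunks}
\sum_{Z\in\cZ_x}\sqrt{|Z|}\le\sqrt{N/K},\qquad\text{and hence}\qquad\sum_{Z\in\cZ_x}|Z|\le N/K .
\end{equation}
The same holds for every $y$.

Each chunk $Z$ on the $\cX$ side defines an instance on the rectangle $\{x:Z\in\cZ_x\}\times\cY$. It has the conditional distribution and the sets $A_x\cap Z$ and $B_y\cap Z$. Its parameters are $(|Z|,\min(a,|Z|),\min(b,|Z|))$. Chunks on the $\cY$ side define instances in the same way.

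\paragraph{Cell instances.}
Apply Lemma~\ref{lem:cells} to $\bB$ with $\Theta=4\ell\Theta_B$, $\beta=\beta_B$ and $\xi=K^{-10}$. Its hypotheses hold, since $\Theta_B\ge L\ge K^{20}$ and $u\le3\ell^2K^{10}$. Fix a cell $G$, condition $y$ on it, and let $v$ be the mean of $\bB$ there. Split $W$ into
\[
W_1=\{i:v_i\ge b/(2KN)\}\qquad\text{and}\qquad W_2=W\setminus W_1 .
\]
We claim that, except with probability $2e^{-\ell}$,
\begin{equation}\label{eq:sparse}
|\bA\cap\bB|=1\quad\text{implies}\quad|\bA\cap W_1|\le a/K\ \text{ and }\ |\bB\cap W_2|\le b/K .
\end{equation}

For the first inequality, Cauchy--Schwarz gives
\[
\E\ip{\bA}{\bB-v}^{2\ell}=\big\langle\E\bA^{\otimes2\ell},\,\E(\bB-v)^{\otimes2\ell}\big\rangle\le\Big(\E\ip{\bA}{\bA^*}^{2\ell}\cdot\E\ip{\bB-v}{\bB^*-v}^{2\ell}\Big)^{1/2}.
\]
By Lemma~\ref{lem:moment} for $\bA$ and Lemma~\ref{lem:cells} for $\bB$,
\[
\|\ip{\bA}{\bB-v}\|_{2\ell}=O\big(\ell\sqrt{\xi\,\Theta_A\Theta_B}\big)=O(\ell K^{-4}L).
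\]
By Markov's inequality, $|\ip{\bA}{\bB-v}|$ is at most $e$ times this bound, except with probability $e^{-2\ell}$. In that case $|\bA\cap\bB|=1$ implies
\[
\ip{\bA}{v}\le1+O(\ell K^{-4}L)\le L/(2K^2).
\]
The definition of $W_1$ then gives $|\bA\cap W_1|\le a/K$.

For the second inequality, let $E$ be the event $|\bB\cap W_2|>b/K$. We have $\ip{v}{W_2}\le b/(2K)$. If $E$ had probability at least $e^{-u}$, Lemma~\ref{lem:cells} would give
\[
\frac b{2K}<\ip{v_E-v}{W_2}\le\xi\sqrt{4\ell\Theta_BN}=2K^{-10}\sqrt{\ell K}\,b ,
\]
which is false. This proves~\eqref{eq:sparse}.

We define two instances on $\cX\times G$. The first has the sets $A'_x\cap W_1$ and $B'_y$, where the former is replaced by $\emptyset$ if it has more than $a/K$ elements. The second has the sets $A'_x$ and $B'_y\cap W_2$, where the latter is replaced by $\emptyset$ if it has more than $b/K$ elements. Their parameters are $(N,a/K,b)$ and $(N,a,b/K)$. Both have load $L/K=L^{0.995}$.

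\paragraph{The detector and its error.}
In each chunk or cell instance, the product of the three parameters is at most $Nab/K$. So induction supplies a detector for each of them. Extend these by zero, and let $F$ be their OR. All the new sets are subsets of the original ones, so $F=0$ whenever $A_x\cap B_y=\emptyset$.

Suppose $A_x\cap B_y=\{i\}$. If $i\notin A'_x$ or $i\notin B'_y$, then $(x,y)$ has a unique intersection in some chunk instance. Otherwise, by~\eqref{eq:sparse}, it has a unique intersection in one of the two instances of the cell containing $y$. The exceptions, including those $y$ that lie in no cell, have total probability at most $3e^{-\ell}$.

It remains to add the errors of the detectors, each weighted by the probability of its rectangle. By~\eqref{eq:chunks}, the chunks on the $\cX$ side contribute at most
\[
e^{-\ell}ab\,\E_x\sum_{Z\in\cZ_x}|Z|\le e^{-\ell}Nab/K .
\]
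The same bound holds on the $\cY$ side. The cell instances contribute at most $2e^{-\ell}Nab/K$. So the error of $F$ is at most $e^{-\ell}(3+4Nab/K)\le e^{-\ell}Nab$.

\paragraph{The cost.}
On each side, group the chunks according to the power of two $z$ with $z\le|Z|<2z$. There are $O(\ell)$ groups. By~\eqref{eq:chunks}, each entry lies in at most $s_z=\sqrt{N/(Kz)}$ rectangles of a group, and $s_z\ge1$ if the group is nonempty. Each detector in the group has cost at most $\ell^{C_1+2C_2}(2z)^{1/4}$. By Lemma~\ref{lem:or}, the OR of one group has cost
\[
O\Big(\sqrt{s_z}\,(\beta+\ell)+\ell^{C_1+2C_2+1}(N/K)^{1/4}\Big),
\]
where $\beta$ is $\beta_A$ or $\beta_B$ according to the side.

On the $\cX$ side, $\sqrt{s_z}\,\beta_A\le2\ell^2N^{1/4}$. On the $\cY$ side, $z\ge\Theta_B/2\ge L$, so
\[
\sqrt{s_z}\,\beta_B\le(N/L)^{1/4}L^{1/5}\le N^{1/4}.
\]
Also $K^{1/4}\ge\ell^{2C_2+3}$. Thus each group has cost $O(\ell^{C_1-2}N^{1/4})$. Applying Lemma~\ref{lem:or} to the $O(\ell)$ groups, the OR of all chunk detectors has cost $O(\ell^{C_1-1}N^{1/4})$.

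There are at most $2e^{\beta_B}$ cell instances, and each entry lies in at most two of their rectangles. Since $\beta_B=L^{1/5}\le N^{1/4}$, the OR of their detectors has cost
\[
O\big(N^{1/4}+\ell^{C_1}N^{1/4}(0.995\log L)^{C_2}\big).
\]
One more application of Lemma~\ref{lem:or} gives
\[
\cost(F)\le C_4\,\ell^{C_1}N^{1/4}\Big(\frac1\ell+0.995^{C_2}(\log L)^{C_2}\Big),
\]
where $C_4$ is an absolute constant independent of $C_1,C_2,C_3$. Choose $C_2$ so that $C_4\cdot0.995^{C_2}\le\frac12$, and take $\ell_0\ge2C_4$. This closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:reduction}, taking for $r$ the bound of Theorem~\ref{thm:rank}. Since $m$ and $1/\eta$ are $\poly(k/\epsilon)$, we have $\log r\le k^{1/4}\polylog(k/\epsilon)$.
\end{proof}

\appendix
\section{Description of the algorithm \textsf{Estimate-norms}}\label{app}

The algorithm draws independent uniform points $x^1,\dots,x^q$. For each $i\in[M]$ and $p\in[q]$, it averages $f$ over $q'$ uniform points that agree with $x^p$ on $T_i$, and calls the result $\phi_{i,p}$. Its estimate for a coefficient vector $c$ is
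\[
\frac1q\sum_{p\le q}\Big|\sum_ic_i\phi_{i,p}\Big| .
\]

\begin{proof}[Proof of Lemma~\ref{lem:estimate}]
Consider the true norm $\|\sum_ic_if_{T_i}\|_1$ and its empirical version $\frac1q\sum_p|\sum_ic_if_{T_i}(x^p)|$. Both are $1$-Lipschitz in $c$ with respect to the $\ell_1$ norm. The cube $[-1,1]^M$ has an $\alpha/4$-net in that norm with at most $(10M/\alpha)^M$ points.

Take $q=O\big(M^2\alpha^{-2}(M\log(10M/\alpha)+\log(1/\delta))\big)$. By Hoeffding's inequality and a union bound, with probability at least $1-\delta/2$ the two quantities differ by at most $\alpha/4$ on the net. They then differ by at most $3\alpha/4$ everywhere.

Take $q'=O(M^2\alpha^{-2}\log(Mq/\delta))$. With probability at least $1-\delta/2$, every $\phi_{i,p}$ is within $\alpha/(4M)$ of $f_{T_i}(x^p)$. This adds at most $\alpha/4$ to the error. The algorithm makes $Mqq'$ queries.
\end{proof}

\end{document}
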